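Claude

*Autonomous unpublished manuscript*

*Algebraic Geometry*

# The classes of smooth subvarieties of small codimension in an abelian variety

> ***Abstract*** – *Let $(X,\theta)$ be a very general principally polarized abelian variety, or a very general Jacobian, of dimension at least $2c\log_2(8c)$. We compute the subgroup of $H^{2c}(X,\mathbf Z)$ generated by the classes of smooth subvarieties: it is $\mathbf Z\theta^c$. On a Jacobian, its index in the group of algebraic classes is therefore exactly $c!$. A subvariety whose class lies outside this subgroup fails to be a local complete intersection along a subset whose codimension is bounded in terms of $c$ alone.*

We work over $\mathbf C$. On a principally polarized abelian variety $(X,\theta)$ of dimension $n$, the classes $\theta_c=\theta^c/c!$, for $0\le c\le n$, are integral and indivisible. We call $(X,\theta)$ *Hodge-general* if they span the space of rational Hodge classes. A very general principally polarized abelian variety is Hodge-general, and so is the Jacobian of a very general curve ([4], §§17.4–17.5). On a Jacobian, $\theta_c$ is algebraic: it is the class of the Brill–Noether locus $W_{n-c}$.

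Borel and Haefliger asked whether smooth subvarieties generate the group of algebraic classes of a projective manifold ([5]). They do below the middle dimension ([13]), but not in general ([11]). This leaves the problem of *computing the subgroup they generate*. On a very general Jacobian it was known for $c=2$, where it is $\mathbf Z\theta^2$ ([7] for $n\ge7$, [2] for $n=6$). In higher codimension, the best result I know of concerns parity. Benoist and Debarre proved that a smooth subvariety of class $d\theta_c$ has $d$ even when $n\ge 4c-2$ and $\alpha(c+\alpha(c))>\alpha(c)$, where $\alpha$ is the sum of the binary digits ([2]). On a very general principally polarized abelian variety of dimension $n\ge4$, the integer $d$ is in fact even for all subvarieties with $2\le c<n$ ([9]), but this says nothing about Jacobians.

This Note solves the problem in every codimension, for $n$ large. We prove that, *if $(X,\theta)$ is Hodge-general and $n\ge 2c\log_2(8c)$, the smooth subvarieties of codimension $c$ generate $\mathbf Z\theta^c$*. It follows that *on a very general Jacobian of such a dimension, the group of algebraic classes modulo classes of smooth subvarieties is cyclic of order $c!$*. It also follows that *on a very general principally polarized abelian variety of such a dimension, the classes of smooth subvarieties of codimension $c$ are exactly those of complete intersections*. The second statement is a cohomological analogue of Hartshorne's conjecture. We do not prove that the subvarieties themselves are complete intersections.

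As in [7] and [2], the proof combines a theorem of Barth–Lefschetz type with an integrality theorem. Those papers apply Riemann–Roch, whereas we show that the Chern character of the normal bundle is itself integral in low degrees. This forces its Chern roots to be algebraic integers.

## 1. Preliminaries

Fix $c\ge2$. Let $\lambda(c)$ be the least common multiple of $1,\dots,c$, and let $v_p$ denote the $p$-adic valuation. Set
$$\mu(c)=\max\{\,\ell\,v_p(\ell)\ :\ 1\le \ell\le c,\ p\text{ prime}\,\},\qquad b(c)=4c+2\mu(c)+2. \tag{1}$$
We have $\mu(c)\le c\log_2c$, hence $b(c)\le 2c\log_2(8c)$. The first values are as follows.

| $c$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|
| $\mu(c)$ | 2 | 3 | 8 | 8 | 8 | 8 | 24 | 24 | 24 |
| $b(c)$ | 14 | 20 | 34 | 38 | 42 | 46 | 82 | 86 | 90 |

Part b) of the next statement is a form of a theorem of de Smit ([15]).

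**PROPOSITION 2.** – *Let $y_1,\dots,y_c$ be complex numbers whose elementary symmetric functions $a_1,\dots,a_c$ are rational, and let $M\ge1$. Assume that $s_k=y_1^k+\dots+y_c^k$ is an integer for $M\le k\le M+c-1$.*

*a) If $M\ge c$, then $\lambda(c)a_c$ is an integer.*

*b) If $M>\mu(c)$, then $a_1,\dots,a_c$ are integers.*

Fix a prime $p$ and embed $\mathbf Q(y_1,\dots,y_c)$ in a finite extension of $\mathbf Q_p$. Let $\mathcal O$ be the ring of integers of this extension and $v$ its valuation, normalized by $v(p)=1$. If all the $y_i$ are in $\mathcal O$, the $a_i$ are $p$-integral.

Otherwise, number the $y_i$ so that $y_1,\dots,y_\ell$ have valuation $-\sigma<0$ and the others have larger valuation. The product $y_1\cdots y_\ell$ is the only term of least valuation in $a_\ell$, so $v(a_\ell)=-\ell\sigma$. Since $a_\ell$ is rational, we get $\ell\sigma\ge1$.

Put $z_i=y_i/y_1$ and
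$$g=\prod_{i\le \ell}(T-z_i),\qquad h=\prod_{i>\ell}(T-z_i).$$
These polynomials lie in $\mathcal O[T]$. The constant term of $g$ is a unit, and $h$ reduces to $T^{c-\ell}$ modulo the maximal ideal. Hence $T^Mh$ is invertible in $\mathcal O[T]/(g)$. Let $w\in\mathcal O[T]$ be a polynomial of degree $<\ell$ representing its inverse. The polynomial
$$e=T^Mhw=\sum_{k=M}^{M+c-1}e_kT^k\in\mathcal O[T]$$
takes the value $1$ at $z_1,\dots,z_\ell$ and vanishes at the other $z_i$. Therefore
$$\ell=\sum_{i=1}^c e(z_i)=\sum_{k=M}^{M+c-1}e_k\,y_1^{-k}s_k ,$$
and $v(\ell)\ge M\sigma$.

This gives $M\le \ell\,v(\ell)\le\mu(c)$, so the case under consideration cannot occur in b). If $M\ge c$, it gives $v(a_c)\ge-c\sigma\ge-v(\ell)\ge-v(\lambda(c))$, which proves a). ∎

**PROPOSITION 3.** – *Let $Y$ be a closed algebraic subset of an abelian variety $X$. Assume that the restriction $H^{2j}(X,\mathbf Z)\to H^{2j}(Y,\mathbf Z)$ is onto for all $j\le r$. Then, for every complex vector bundle $E$ on $Y$ and every $k\le r$, the class $\operatorname{ch}_k(E)\in H^{2k}(Y,\mathbf Q)$ is in the image of $H^{2k}(X,\mathbf Z)$.*

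Triangulate $Y$, and let $F^j$ be the subgroup of the topological $K$-group $K^0(Y)$ consisting of the elements that vanish on the $(2j-1)$-skeleton. We use three properties of the Atiyah–Hirzebruch spectral sequence ([1], §2):

- every element of $F^j$ is represented by a class in $H^{2j}(Y,\mathbf Z)$;
- two elements of $F^j$ with a common representative differ by an element of $F^{j+1}$;
- $\operatorname{ch}_k$ vanishes on $F^j$ for $k<j$.

Since $X$ is a product of circles, any $\beta\in H^{2j}(X,\mathbf Z)$ with $j>0$ is an integral combination of pull-backs of the generator of $H^{2j}(S^{2j},\mathbf Z)$ by maps $X\to(S^1)^{2j}\to S^{2j}$. The same combination of pull-backs of the Bott class is an element of $K^0(X)$ with Chern character $\beta$. Its restriction to $Y$ lies in $F^j$ and is represented by $\beta|_Y$. For $j=0$, multiples of the trivial bundle play the same role.

Subtracting such elements for $j=0,1,\dots,r$ in turn, we obtain $[E]=\eta|_Y+\xi$, where $\eta\in K^0(X)$ has integral Chern character and $\xi\in F^{r+1}$. The proposition follows. ∎

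Now let $V$ be a closed subscheme of pure codimension $c$ of an abelian variety $X$ of dimension $n$, and let $b$ be an integer with $2c+2\le b\le n$. We say that $V$ is *regularly embedded in codimension $b$* if it is a local complete intersection outside a closed subset $\Sigma$ of codimension $>b$ in $X$. For $b=n$, this means that $\Sigma$ is empty.

In this situation, let $Y$ be the intersection of $V$ with $n-b$ general members of a very ample linear system. It is a nonempty local complete intersection of pure dimension $b-c$, and it is disjoint from $\Sigma$.

**PROPOSITION 4.** – *If $X$ is simple and $V$ is regularly embedded in codimension $b$, the restriction $H^i(X,\mathbf Z)\to H^i(Y,\mathbf Z)$ is bijective for $i\le b-2c-2$.*

For $V$ smooth this is due to Sommese, with a slightly better range ([16]; see also [6]). We give a proof that allows singularities. Let $\Lambda$ be an algebraic closure of $\mathbf F_p$, and let $\delta:X\times X\to X$ be the map $(x,y)\mapsto x-y$. For coefficients of characteristic zero, the following lemma goes back to Krämer and Weissauer ([14]).

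**LEMMA 5.** – *Let $P$ and $Q$ be perverse sheaves of $\Lambda$-vector spaces on the simple abelian variety $X$, and set $K=R\delta_*(P\boxtimes Q)$. The sheaves $\mathcal H^i(K)$ are locally constant for $i<-n$.*

We use two known facts about a perverse sheaf $R$ on $X$, with coefficients in $\Lambda$.

*(i)* For a general local system $L$ of rank one, $H^i(X,R\otimes L)=0$ for all $i\neq0$ ([3], th. 1.1, which holds over any field).

*(ii)* The components of the micro-support of $R$ are conormal varieties $T_Z^*X$, and each occurs in the characteristic cycle with a multiplicity $m_Z>0$ ([12], chap. VIII–X). Moreover,
$$\chi(X,R)=\sum_Z m_Z\deg\gamma_Z ,$$
where $\gamma_Z:T^*_ZX\to H^0(X,\Omega^1_X)$ is the Gauss map ([10]). This formula only involves the constructible function attached to $R$, so it holds for any coefficient field.

We first check that $\deg\gamma_Z>0$ for $Z\ne X$. The canonical $1$-form of $T^*X$ vanishes on every subvariety of $T^*_ZX$. If the fiber of $\gamma_Z$ over $\omega$ contains a curve $\Gamma\times\{\omega\}$, the form $\omega$ therefore vanishes on $\Gamma$, hence on the abelian subvariety generated by $\Gamma-\Gamma$. As $X$ is simple, $\omega=0$. Now $T^*_ZX$ has dimension $n$ and is not the zero section, so $\gamma_Z$ is dominant.

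By *(ii)*, a perverse sheaf with Euler characteristic zero thus has its micro-support in the zero section. It is then a local system placed in degree $-n$.

For $L$ of rank one we have $\delta^*L\simeq L\boxtimes L^{-1}$, hence
$$H^\bullet(X,K\otimes L)\simeq H^\bullet(X,P\otimes L)\otimes H^\bullet(X,Q\otimes L^{-1}).$$
Take $L$ general. By *(i)*, the right side is concentrated in degree $0$. By *(i)* again, the perverse spectral sequence gives
$$H^j(X,K\otimes L)\simeq H^0\bigl(X,{}^{\mathfrak p}\mathcal H^j(K)\otimes L\bigr),$$
and this space has dimension $\chi(X,{}^{\mathfrak p}\mathcal H^j(K))$. So ${}^{\mathfrak p}\mathcal H^j(K)$ is a shifted local system for every $j\ne0$, and the truncation ${}^{\mathfrak p}\tau_{<0}K$ has locally constant cohomology sheaves. Since ${}^{\mathfrak p}\tau_{\ge0}K$ has no cohomology sheaves in degrees $<-n$, the lemma follows. ∎

We return to Proposition 4, and put $m=b-2c$. On a local complete intersection of pure dimension $e$, the complex $\Lambda[e]$ is perverse ([8], §5.1). Let $j:V\smallsetminus\Sigma\to V$ be the inclusion and set
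$$P={}^{\mathfrak p}\mathcal H^0\bigl(Rj_*\Lambda[n-c]\bigr),\qquad A=P[c-n],$$
both viewed as complexes on $X$. The complex $\Lambda_V[n-c]$ is in perverse degrees $\le0$, and $Rj_*\Lambda[n-c]$ is in perverse degrees $\ge0$. The adjunction map between them therefore factors through $P$. This gives a morphism $u:\Lambda_X\to\Lambda_V\to A$ whose restriction to $Y$ is an isomorphism. Let $C$ be its cone.

For a constructible complex $G$ on $X$, put $\Phi(G)=R\delta_*(G\boxtimes\Lambda_Y)$. Proper base change and the Künneth formula give
$$\Phi(G)_0\simeq R\Gamma(Y,G|_Y),\qquad H^\bullet(X,\Phi(G))\simeq H^\bullet(X,G)\otimes H^\bullet(Y,\Lambda).$$
The cohomology sheaves of $\Phi(\Lambda_X)$ are constant, because $\delta:X\times Y\to X$ is a trivial fibration. Those of $\Phi(A)$ are locally constant in degrees $<m$, by Lemma 5 applied to $P$ and $Q=\Lambda_Y[b-c]$. The morphism $\Phi(u)$ is an isomorphism on the stalks at $0$. As $X$ is connected, it is an isomorphism on all cohomology sheaves of degree $<m$.

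It follows that $\mathcal H^i(\Phi(C))=0$ for $i\le m-2$. Since $H^0(Y,\Lambda)\neq0$, the Künneth formula yields $H^i(X,C)=0$ in the same range. Thus $H^i(X,\Lambda)\to H^i(X,A)$ is bijective for $i\le m-2$ and injective for $i=m-1$.

We now restrict from $V$ to $Y$. Let $V=V_0\supset V_1\supset\dots\supset V_{n-b}=Y$ be the successive hyperplane sections. Restriction to a Cartier divisor lowers perverse degrees by at most one, so $A|_{V_k}$ is in perverse degrees $\ge n-c-k$. The variety $V_k\smallsetminus V_{k+1}$ is affine, and Artin's vanishing theorem ([8], §5.2) gives
$$H^i_c(V_k\smallsetminus V_{k+1},A)=0\qquad\text{for } i<n-c-k.$$
Hence $H^i(X,A)\to H^i(Y,\Lambda)$ is bijective for $i<b-c$.

Combining the two steps, we get $H^i(X,Y;\Lambda)=0$ for $i\le m-1$. This holds for every prime $p$, so the finitely generated groups $H_i(X,Y;\mathbf Z)$ vanish for $i\le m-1$. So do the groups $H^i(X,Y;\mathbf Z)$, and Proposition 4 is proved. ∎

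## 2. Divisibility of the class of a subvariety

When $(X,\theta)$ is Hodge-general, a subscheme of pure codimension $c$ has class $d\theta_c$ for some positive integer $d$.

**THEOREM 6.** – *Let $(X,\theta)$ be a Hodge-general principally polarized abelian variety of dimension $n$. Let $V\subset X$ be a closed subscheme of pure codimension $c\ge2$ and class $d\theta_c$, regularly embedded in codimension $b\le n$.*

*a) If $b\ge6c$, then $d$ is divisible by $c!/\lambda(c)$.*

*b) If $b\ge b(c)$, then $d$ is divisible by $c!$.*

Set $M=c$ in case a) and $M=\mu(c)+1$ in case b), and put $r=M+c-1$. In both cases $b\ge 4c+2M$, so that
$$2c\le 2r\le b-2c-2 .$$
The variety $X$ has Picard number one, hence is simple. Take $Y\subset V$ as in Proposition 4. The restriction $H^i(X,\mathbf Z)\to H^i(Y,\mathbf Z)$ is bijective for $i\le 2r$.

Let $N$ be the restriction to $Y$ of the normal bundle of $V\smallsetminus\Sigma$ in $X$. It is an algebraic vector bundle of rank $c$. A twist of $N$ is pulled back from a Grassmannian, so $c_i(N)$ lies in the $i$-th step of the Hodge filtration of $H^{2i}(Y,\mathbf C)$. For $i\le c$, the restriction $H^{2i}(X,\mathbf Q)\to H^{2i}(Y,\mathbf Q)$ is an isomorphism of mixed Hodge structures. Hence $c_i(N)$ is the restriction of a Hodge class, and we can write
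$$c_i(N)=a_i\,\theta^i|_Y,\qquad a_i\in\mathbf Q .$$

Define complex numbers $y_1,\dots,y_c$ by $\prod_i(1+y_it)=1+a_1t+\dots+a_ct^c$. Then
$$\operatorname{ch}_k(N)=(y_1^k+\dots+y_c^k)\,\theta_k|_Y .$$
For $k\le r$, Proposition 3 shows that this class is the restriction of an integral class on $X$. The restriction is injective in degree $2k$ and $\theta_k$ is indivisible, so $y_1^k+\dots+y_c^k$ is an integer for all $k\le r$. By Proposition 2, $\lambda(c)a_c$ is an integer in case a), and all the $a_i$ are integers in case b).

It remains to relate $a_c$ to $d$. The class of $V$ is $\operatorname{ch}_c(\mathcal O_V)$. Since $V$ is a local complete intersection along $Y$, the derived restriction of $\mathcal O_V$ to $Y$ has homology sheaves $\wedge^iN^*$. Consequently,
$$[V]|_Y=\operatorname{ch}_c\Bigl(\sum_i(-1)^i\,[\wedge^iN^*]\Bigr)=c_c(N)=a_c\,\theta^c|_Y .$$
By injectivity, $[V]=a_c\theta^c$. This means $d=c!\,a_c$, which proves both assertions. ∎

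**COROLLARY 7.** – *Let $(X,\theta)$ be Hodge-general of dimension $n\ge b(c)$, and let $V$ be a subvariety of codimension $c$ whose class is not an integral multiple of $\theta^c$. The set of points at which $V$ is not a local complete intersection is nonempty, of dimension at least $n-b(c)$.*

Otherwise $V$ would be regularly embedded in codimension $b(c)$, and Theorem 6 b) would apply. ∎

## 3. Smooth subvarieties

A smooth subvariety is regularly embedded in codimension $n$. For such subvarieties, the divisibility in Theorem 6 b) is the best possible.

**THEOREM 8.** – *Let $c\ge 2$, and let $(X,\theta)$ be a Hodge-general principally polarized abelian variety of dimension $n\ge b(c)$.*

*a) The subgroup of $H^{2c}(X,\mathbf Z)$ generated by the classes of smooth subvarieties is $\mathbf Z\theta^c$. The local complete intersection subschemes of pure codimension $c$ generate the same subgroup.*

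*b) If $(X,\theta)$ is a Jacobian, the quotient of the group of algebraic classes by this subgroup is cyclic of order $c!$, generated by the class of $W_{n-c}$.*

*c) If $(X,\theta)$ has a smooth theta divisor, in particular if it is very general, the classes of smooth subvarieties of codimension $c$ are exactly the classes $e\theta^c$ with $e$ a positive integer. Each of them is the class of a smooth complete intersection.*

Theorem 6 b), with $b=n$, shows that every local complete intersection of pure codimension $c$ has its class in $\mathbf Z\theta^c$. Let $\Theta$ be a theta divisor. The linear system $|k\Theta|$ has no base points for $k\ge2$. By Bertini's theorem, $2^c\theta^c$ and $3^c\theta^c$ are therefore classes of smooth subvarieties, and a) follows.

On a Hodge-general Jacobian, $\theta_c$ generates the group of integral Hodge classes of degree $2c$. It is the class of $W_{n-c}$ by Poincaré's formula, and this gives b).

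For c), the class of a smooth subvariety is $e\theta^c$ with $e\in\mathbf Z$ by a), and $e>0$ because its degree is positive. Conversely, if $\Theta$ is smooth, then $|e\Theta|$ has a smooth member $D$ for every $e\ge1$. By Kleiman's transversality theorem, $D$ and $c-1$ general translates of $\Theta$ meet transversally. Their intersection has class $e\theta^c$, and it is connected by the Lefschetz theorem. ∎

**COROLLARY 9.** – *Under the hypotheses of Theorem 8, let $V$ be a smooth subvariety of $X$ of class $e\theta^c$. Every Chern number of $V$ is divisible by $e\cdot n!$.*

In the proof of Theorem 6 b), take $b=n$, so that $Y=V$. All the $a_i$ are integers, hence $c(T_V)=c(N)^{-1}$ is a polynomial in $\theta|_V$ with integer coefficients. Finally, $\int_V\theta^{n-c}=e\cdot n!$. ∎

*Remark* 10. – Some lower bound on $n$ is necessary. In the Jacobian of a general curve, $W_{n-c}$ is smooth for $n\le 2c+1$, and its singular locus has dimension $n-2c-2$ for larger $n$. The bounds of Corollary 7 and Theorem 8 are thus optimal up to a factor of order $\log c$. For $c=2$, the bound $n\ge 6$ of [2] is better than ours. For $c\ge3$ and $2c+2\le n<b(c)$, our method does not determine the subgroup generated by smooth subvarieties, although Theorem 6 a) determines its index up to a divisor of $\lambda(c)$ once $n\ge6c$.

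The logarithm cannot be removed from Proposition 2. If $c=2^a$ and the $y_i$ are the roots of $T^c-\frac12$, then $s_k$ is an integer for every $k<(a+1)c=\mu(c)+c$, while $a_c$ is not an integer.
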